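\documentclass[a4paper,11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{btthm}{Theorem A}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remarks}{Remarks}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\n}{{\bm n}}
\newcommand{\m}{{\bm m}}
\newcommand{\z}{{\bm z}}
\newcommand{\la}{{\bm\lambda}}
\newcommand{\ga}{{\bm\gamma}}
\newcommand{\ka}{{\bm\kappa}}
\newcommand{\rh}{{\bm\rho}}
\newcommand{\tht}{{\bm\theta}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}

\title{A Birkhoff--Trjitzinsky theorem in several variables}
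\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the Birkhoff--Trjitzinsky theorem to holonomic sequences in any number of variables, and thus to the coefficients $a_\n$ of every D-finite power series, convergent or not. No assumption is made on the singularities. We show that $a_\n$ has a complete asymptotic expansion in every real direction, rational or not, and more generally along every curve $\ga(t)$ given by sums of powers of $t$. We also obtain expansions that are uniform in scaling windows $\n=\ga(t)+(\lambda_1t^{\theta_1},\dots,\lambda_dt^{\theta_d})$, for $\la$ away from an algebraic hypersurface. These windows include all stretched diagonal limits and the power-law critical windows of phase transitions. The terms of the expansion have the form
\[
I(\la)\cdot t^{-\beta}(\log t)^k\cdot\rh(\la)^{-\n}\,t^{\ka\cdot\n}\,e^{Q(\la,t)},
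\]
where $\rh$ and $Q$ are algebraic in $\la$ and the scaling function $I$ is D-finite. Every expansion comes with a matching lower bound.
\end{abstract}

\section{Introduction}

\paragraph{The univariate theorem.}
Two general results describe the asymptotics of a sequence with one index. The transfer theorem of Flajolet and Odlyzko \cite{FO} starts from a local expansion of the generating function. The theorem of Birkhoff and Trjitzinsky \cite{BT} needs only a recurrence. See \cite{Imm,vdPS} for modern treatments and \cite{WZ} for its use in enumeration.

\begin{btthm}[Birkhoff--Trjitzinsky]
A sequence satisfying a nontrivial linear recurrence with polynomial coefficients is, for large $n$, a finite sum of sequences with asymptotic expansions
\[
\rho^{-n}\,n^{\kappa n}\,e^{Q(n)}\sum_{k\ge0}I_k(\log n)\,n^{-\beta-k/q}.
\]
Here $\rho\in\C^*$, $\kappa\in\mathbb Q$, $\beta\in\C$, $q$ is a positive integer, $Q$ is a polynomial in $n^{1/q}$, and the $I_k$ are polynomials.
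\end{btthm}

Chen \cite{Chen} extended the transfer theorem to several variables. In the limit $n_i=\lambda_it^{\theta_i}$, he found expansions in powers of $t$ whose coefficients are \emph{scaling functions} of $(\lambda_1,\dots,\lambda_d)$. His main hypothesis, $\Delta$-analyticity in every coordinate, is restrictive: he shows that it fails for all genuinely multivariate rational functions. Other methods cover other classes of singularities (see Section~\ref{sec:disc}).

This leaves a basic question. Do the coefficients of an arbitrary D-finite function have asymptotic expansions at all, and of what form? We answer it by extending Theorem~A to $d$ variables.

\paragraph{Holonomic sequences.}
Bold letters denote vectors with $d$ components. We write $\rh^{\n}=\prod_i\rho_i^{n_i}$ and $\la t^\tht=(\lambda_1t^{\theta_1},\dots,\lambda_dt^{\theta_d})$. A sequence $a:\Z^d\to\C$ is \emph{holonomic} \cite{Zei} if the sequences
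\begin{equation}\label{eq:hol}
\n\mapsto\n^{\bm\alpha}a_{\n+\m},\qquad \bm\alpha\in\mathbb N^d,\quad\m\in\Z^d,\quad|\bm\alpha|+|\m|\le k,
\end{equation}
span a space of dimension $O(k^d)$. A formal series or an analytic function is \emph{D-finite} if its partial derivatives of all orders span a finite-dimensional space over the rational functions.

The coefficients of a D-finite series $A(\z)=\sum a_\n\z^\n$, extended by zero, form a holonomic sequence (Lemma~\ref{lem:closure}). The class contains the algebraic functions and the diagonals of rational functions. It also contains functions with irregular singularities, and divergent series such as the one with coefficients $\sum_k k!\binom{n_1}k\binom{n_2}k$.

\paragraph{Curves and windows.}
A \emph{curve} is a finite sum $\ga(t)=\sum_\alpha\ga_\alpha t^\alpha$ with real exponents $\alpha>0$ and $\ga_\alpha\in\R^d$. A \emph{window} consists of a curve, possibly zero, and a vector $\tht\in\R_{>0}^d$. It describes the regime
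\begin{equation}\label{eq:window}
\n=\bm\nu(\la,t):=\ga(t)+\la t^\tht,\qquad t\to\infty,\quad\la\in\R^d\text{ bounded}.
\end{equation}
The case $\ga=0$ is the stretched diagonal limit of \cite{Chen}. If moreover $\tht=(1,\dots,1)$, it is the diagonal limit of \cite{PWM}. A nonzero curve lets us zoom in on a phase transition. For example, the Airy phenomena of \cite{BFSS} occur for $\ga(t)=(t,ct)$ and $\tht=(\frac23,\frac23)$.

\paragraph{Preliminary definitions.}
A \emph{box} $U\subset\R^d$ is a product of compact intervals of positive length. A function is analytic on $U$ if it is analytic near $U$. An \emph{exponential factor} on $U$ is an expression
\begin{equation}\label{eq:E}
E=\rh(\la)^{-\n}\,t^{\ka\cdot\n}\,e^{Q(\la,t)},\qquad Q(\la,t)=\sum_{\alpha>0}q_\alpha(\la)t^\alpha.
\end{equation}
Here $\ka\in\R^d$, the sum is finite, the $\rho_i$ and $q_\alpha$ are algebraic functions analytic on $U$, and the $\rho_i$ have no zero on $U$. A \emph{power-log series} on $U$ is a formal sum
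\[
f=\sum_{\beta\in\C}I_\beta(\la,\log t)\,t^{-\beta},
\]
where each $I_\beta$ is a polynomial in $\log t$ whose coefficients are analytic on a fixed neighborhood of $U$. We require that the part $f^{\le p}$ with $\Re\beta\le p$ be a finite sum for every $p$.

\begin{definition}[Sharp expansion]
Let $(E_j)_{j\in J}$ be finitely many distinct exponential factors, and let the $f_j$ be nonzero power-log series. We call $\sum_jE_jf_j$ a \emph{sharp expansion} of $a$ on a set of pairs $(\n,t)$ if, uniformly on this set as $t\to\infty$,
\begin{align}
a_\n&=\sum_{j\in J}E_jf_j^{\le p}+O\Big(t^{-p}\max_{j\in J}|E_j|\Big)&&\text{for every }p,\label{eq:exp}\\
\max_{|\m|\le C}|a_{\n+\m}|&\ge t^{-C}\max_{j\in J}|E_j|&&\text{for some }C.\label{eq:low}
\end{align}
When $J$ is empty, this means that $a_\n=0$ for large $t$.
\end{definition}

By \eqref{eq:low}, the error in \eqref{eq:exp} is measured against the true size of the sequence. The maximum over $\m$ is needed because single terms may vanish, for instance by parity.

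\paragraph{Main results.}
Our first theorem is uniform in $\la$.

\begin{theorem}[Expansion in windows]\label{thm:window}
Let $a:\Z^d\to\C$ be holonomic. For every window there is a nonzero polynomial $P\in\R[\la]$ with the following property. On every box $U$ where $P$ has no zero, $a$ has a sharp expansion, valid for all $\n=\ga(t)+\la t^\tht\in\Z^d$ with $\la\in U$. All coefficients of the series $f_j$ are D-finite functions of $\la$, and $|J|$ is bounded in terms of $a$ alone.
\end{theorem}

Our second theorem has no exceptional set. For a curve $\ga$, let $\Lambda_\ga$ be the lattice of integer points in the smallest rational subspace of $\R^d$ containing $\ga$. The integer points within a given distance of $\ga$ lie in finitely many cosets of $\Lambda_\ga$.

\begin{theorem}[Expansion along every curve]\label{thm:curve}
Let $a:\Z^d\to\C$ be holonomic, let $\ga\ne0$ be any curve, and let $\n_0\in\Z^d$. Then $a$ has a sharp expansion
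\[
\sum_{j\in J}\rh_j^{-\n}\,t^{\ka_j\cdot\n}\,e^{Q_j(t)}\sum_\beta I_{j,\beta}\big(\n-\ga(t),\log t\big)\,t^{-\beta},
\]
valid for $\n\in\n_0+\Lambda_\ga$ with $\n-\ga(t)$ in any bounded set. Here the $\rh_j\in(\C^*)^d$ are constant, the $Q_j$ depend only on $t$, and the $I_{j,\beta}$ are polynomials. In \eqref{eq:low}, one may restrict to $\m\in\Lambda_\ga$.
\end{theorem}

\begin{remarks}~
\begin{enumerate}
\item Theorem~\ref{thm:curve} applies to $\ga(t)=\la t^\tht$ for every $\la\neq0$, including the values excluded by Theorem~\ref{thm:window}. For example, it gives a complete expansion of $a_{n,\lfloor cn^\theta\rfloor}$ for all real $c,\theta>0$, along residue classes of $n$ if $\theta=1$ and $c\in\mathbb Q$.

\item The expansions of \cite{Chen} have one exponential factor, with $\rh$ constant, $\ka=0$ and $Q=0$. In general all three parts of \eqref{eq:E} are needed. For $\n=(\lambda_1t^2,\lambda_2t)$, Stirling's formula gives
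\[
\binom{n_1}{n_2}\sim(\lambda_2/\lambda_1)^{-n_2}\,t^{n_2}\,e^{\lambda_2t}\cdot\frac{e^{-\lambda_2^2/(2\lambda_1)}}{\sqrt{2\pi\lambda_2}}\;t^{-1/2}.
\]

\item The polynomial $P$ cannot be omitted. The sequence $2^{-n_1}\sum_{k\le n_2}\binom{n_1}k$ tends to $1$ on one side of the line $n_1=2n_2$ and is exponentially small on the other. The transition is seen in the window $(2t,t)+\la t^{1/2}$. The sequence $\mathbf 1_{n_1=n_2}$ shows that the cosets in Theorem~\ref{thm:curve} are needed too.
\end{enumerate}
\end{remarks}

In the diagonal limit, the exponential factors are tied to the singularities of the generating function. The \emph{characteristic variety} of $A$ is the set of common zeros $(\z,\bm\xi)$ of the principal symbols of the differential operators with polynomial coefficients that annihilate $A$.

\begin{corollary}[Growth rate]\label{cor:rate}
Let $A(\z)=\sum a_\n\z^\n$ be D-finite and convergent. There are a nonzero polynomial $P$ and a constant $C$ such that, on every box $U$ where $P$ has no zero,
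\[
\lim_{t\to\infty}\frac1t\log\max_{|\n-t\la|\le C}|a_\n|=\max_j\big(-\la\cdot\log|\rh_j(\la)|\big)
\]
for finitely many algebraic maps $\rh_j:U\to(\C^*)^d$, with $\max\varnothing=-\infty$. Each point $(\rh_j(\la),\la/\rh_j(\la))$ lies on the characteristic variety of $A$.
\end{corollary}

The characteristic variety is a finite union of conormal varieties. So the last assertion says that $\rh_j(\la)$ is a critical point of $\z^\la$ on one of finitely many strata, as in the theory for rational functions.

\paragraph{Outline of the rest of the paper.}
Theorem~\ref{thm:window} is proved in Section~\ref{sec:window} and Theorem~\ref{thm:curve} in Section~\ref{sec:curve}. Section~\ref{sec:disc} proves the algebraic facts about holonomic sequences that we use, proves Corollary~\ref{cor:rate}, and reviews earlier work.

\section{Proof of the expansion in windows}\label{sec:window}

A lattice step changes $\la$ by a negative power of $t$. After a scalar factor is removed, the shifts therefore have logarithms, and these form a flat connection that can be solved formally (Steps 1--3). We then show that the formal solution describes the sequence (Steps 4--6).

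\paragraph{The difference system.}
Let $\sigma_i$ be the shift $\n\mapsto\n+\bm e_i$. A polynomial is \emph{integer-linear} if it equals $\m\cdot\n+c$ with $\m\in\Z^d\setminus\{0\}$ and $c\in\C$. The next lemma is proved in Section~\ref{sec:disc}.

\begin{lemma}\label{lem:system}
Let $a$ be holonomic. There are a product $\Pi$ of integer-linear polynomials, matrices $M_1,\dots,M_d\in\GL_r(\C[\n,1/\Pi])$, a row vector $\ell$ over $\C[\n,1/\Pi]$, and a column vector $Y$ whose entries are $\C[\n,1/\Pi]$-linear combinations of shifts of $a$, such that $\sigma_i(M_j)M_i=\sigma_j(M_i)M_j$ and
\[
a_\n=\ell(\n)Y(\n),\qquad Y(\n+\bm e_i)=M_i(\n)Y(\n)
\]
wherever $\Pi$ is nonzero at the points involved.
\end{lemma}

\paragraph{Formal series.}
Fix a window. Let $\F$ be an algebraic closure of $\C(\la)$. Call a subring of $\F$ \emph{admissible} if it has the form $R=\C[\la,1/P_R][y]$, where the minimal polynomial of $y$ has coefficients in $\C[\la,1/P_R]$ and its discriminant is a unit there. Such a ring is stable under the $\partial/\partial\lambda_i$. Every finite subset of $\F$ lies in one, by the primitive element theorem. If $P_R$ has no zero on a box $U$, a choice of branch of $y$ embeds $R$ in the analytic functions on a neighborhood of $U$. We call this a \emph{realization} of $R$ on $U$.

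For a ring $R$, let $K_R$ be the ring of series $f=\sum_{\alpha\in\R}f_\alpha t^\alpha$ with $f_\alpha\in R$ and with finitely many exponents above any given bound. It is complete for the ultrametric norm $\|f\|=\exp\max\{\alpha:f_\alpha\ne0\}$. The union $K$ of the $K_R$ over all admissible $R$ is a field. A \emph{monomial} is an element $ft^\alpha$ with $f\in\F^*$.

A basis of a $K$-vector space defines a sup norm, and any two such norms are equivalent. An element, matrix or operator is \emph{small} if its norm is less than $1$. We will enlarge $R$ finitely many times without comment. Limits are taken inside a single $K_R$ unless stated otherwise.

We embed $\C(\n)$ in $K$ by \eqref{eq:window}, and define
\[
\delta=t\frac\partial{\partial t},\qquad\partial_i=t^{-\theta_i}\frac\partial{\partial\lambda_i},\qquad\sigma_i=\exp\partial_i,\qquad D=\delta-\sum_i\delta(n_i)\,\partial_i .
\]
Thus $\partial_i=\partial/\partial n_i$ at fixed $t$, and $D=t\,\partial/\partial t$ at fixed $\n$. The operators $\partial_1,\dots,\partial_d,D$ commute and are bounded. The $\partial_i$ and $\sigma_i-1$ are small, and $\sigma_i$ extends the shift of $\C(\n)$. The same formulas define operators on the ring $\mathcal N_U$ of power-log series on a box $U$.

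A \emph{system} consists of matrices $M_i\in\GL_r(K)$ and an $r\times r$ matrix $N$ over $K$ such that the operators $S_i=M_i^{-1}\sigma_i$ and $\mathcal D=D-N$ on $K^r$ commute. Explicitly,
\begin{equation}\label{eq:compat}
\sigma_i(M_j)M_i=\sigma_j(M_i)M_j,\qquad DM_i+M_iN=\sigma_i(N)M_i .
\end{equation}
Lemma~\ref{lem:system} gives a system with $N=0$. A \emph{formal solution} on $U$ consists of $H\in\GL_r(\mathcal N_U)$ and $\Phi=\operatorname{diag}(\Phi_1,\dots,\Phi_r)$, where each
\[
\Phi_j=\ka_j\cdot\n\log t-\n\cdot\log\rh_j+Q_j
\]
is a logarithm of an exponential factor, such that
\begin{gather}
\partial_i\Phi_j=\kappa_{ji}\log t-\log\rho_{ji}+\sum_{\beta>0}w_{ji\beta}(\la)\,t^{-\beta}\quad\text{with $w_{ji\beta}$ algebraic},\label{eq:slow}\\
\sigma_i(H)\,e^{\sigma_i\Phi-\Phi}=M_iH,\qquad DH+H\,D\Phi=NH.\label{eq:formal}
\end{gather}
The sum in \eqref{eq:slow} is finite. This condition ensures that the exponential in \eqref{eq:formal} has entries in $\mathcal N_U$.

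\begin{proposition}\label{prop:formal}
For every system, with $d\ge0$, there is an admissible ring $R$ such that each realization of $R$ on a box $U$ yields a formal solution on $U$. The coefficients of $H$ are D-finite. The $\ka_j$ do not depend on the realization, and the $\rho_{ji}$, the $w_{ji\beta}$ and the coefficients of the $Q_j$ are images of fixed elements of $R$.
\end{proposition}

\paragraph{A splitting lemma.}
We use a version of the classical Newton polygon splitting (compare \cite{Lev,Ked,vdPS}). We include its proof because our exponents are arbitrary real numbers and we need to stay inside $K$. Let $T$ be an operator on a finite-dimensional $K$-space $V$ which, in a basis, has one of the forms
\[
\text{(a)}\quad T=B\sigma_i\ \text{ with $B$ invertible},\qquad\qquad\text{(b)}\quad T=\delta+B.
\]
Let $g$ be a monomial, with $\|g\|>1$ in case (b). We say that $T$ is \emph{pure of type} $g$ if $\|B-g\|<\|g\|$ in some basis. In case (b), we also say that $T$ is pure of type $0$ if $\|B\|\le1$ in some basis.

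\begin{lemma}\label{lem:split}
The space $V$ is a direct sum of $T$-stable subspaces that are pure of distinct types. They are stable under every additive map commuting with $T$ that satisfies the Leibniz rule for a derivation of $K$ or, in case (a), is $\sigma_j$-semilinear.
\end{lemma}

\begin{proof}
Suppose first that $V$ is irreducible, of dimension $r$. For $v\ne0$, the vectors $T^kv$ with $0\le k<r$ form a basis. Write $T^rv=\sum_kc_kT^kv$ and $e^\alpha=\max_k\|c_k\|^{1/(r-k)}$. In case (b) with $\alpha\le0$, the type is $0$. Otherwise, in the basis $t^{-\alpha k}T^kv$, the matrix $t^{-\alpha}B$ is a small perturbation of a companion matrix $C$ over $\F$ which is not nilpotent.

If $C$ has two distinct eigenvalues, conjugate it to $\operatorname{diag}(C_1,C_2)$ with disjoint spectra. Let $B_{kl}$ be the corresponding blocks of $t^{-\alpha}B$. The graph of a matrix $X$ is $T$-stable exactly when
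\[
B_{21}+B_{22}\sigma_iX=X(B_{11}+B_{12}\sigma_iX),\qquad\text{resp.}\qquad t^{-\alpha}\delta X+B_{21}+B_{22}X=X(B_{11}+B_{12}X).
\]
Both equations read $C_2X-XC_1=\mathcal F(X)$, where $\mathcal F$ is a contraction of the closed unit ball. For large $R$, the left side is a bijective isometry on matrices over $K_R$. So there is a solution, which contradicts irreducibility. Hence $C$ has a single eigenvalue $f\ne0$. Put $C$ in Jordan form and rescale the $k$-th basis vector by $t^{-\eta k}$, with $\eta>0$ close to $0$. This shows that $T$ is pure of type $ft^\alpha$.

An extension of two pure spaces of the same type is pure, since rescaling one basis by a power of $t$ makes the off-diagonal block as small as we like. Now let $B,B'$ be matrices as in the definition, of distinct types $g,g'$. Then $\|g-g'\|=\max(\|g\|,\|g'\|)$. Hence the map
\[
X\mapsto B\sigma_i(X)-XB',\qquad\text{resp.}\qquad X\mapsto\delta X+BX-XB',
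\]
is $g-g'$ times a small perturbation of the identity, and is bijective. Its surjectivity splits every extension between distinct types. The decomposition follows by induction on the dimension.

Its injectivity gives the last assertion. Indeed, an off-diagonal component of a map satisfying the Leibniz rule is $K$-linear, and so lies in the kernel. For a $\sigma_j$-semilinear map the same holds with $B'$ replaced by $\sigma_j(B')$, which has the same type.
\end{proof}

\paragraph{Step 1. Removing a scalar factor.}
Steps 1--3 prove Proposition~\ref{prop:formal}. The statement is compatible with changes of basis and direct sums, so we assume that the system is indecomposable. By Lemma~\ref{lem:split}, each $S_i$ is then pure. Write its type as
\begin{equation}\label{eq:type}
\rho_i\,t^{-\kappa_i},\qquad\rho_i\in\F^*,\quad\kappa_i\in\R.
\end{equation}
A change of basis multiplies $\det M_i$ by some $f/\sigma_i(f)$, which has leading term $1$. So $\det M_i$ has an $r$-th root $g_i\in K$ with leading term $t^{\kappa_i}/\rho_i$. Put $b=\frac1r\tr N$. Taking determinants and traces in \eqref{eq:compat} gives
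\begin{equation}\label{eq:rankone}
\sigma_j(g_i)/g_i=\sigma_i(g_j)/g_j,\qquad Dg_i/g_i=(\sigma_i-1)b.
\end{equation}
For the first identity, note that both sides have the same $r$-th power and leading term $1$. Thus $(g_i,b)$ is a system of rank one. We now solve it.

In $\mathcal N_U$, let $l_i^0=\kappa_i\log t-\log\rho_i$, and let $l_i=\log g_i$ be the sum of $l_i^0$ and a small element of $K$. With $\mathcal B(x)=x/(e^x-1)$, put $\omega_i=\mathcal B(\partial_i)l_i$. Then $\omega_i-l_i^0$ is a small element of $K$. By \eqref{eq:rankone} we have $(\sigma_j-1)l_i=(\sigma_i-1)l_j$ and $Dl_i=(\sigma_i-1)b$. Applying $\mathcal B(\partial_i)\mathcal B(\partial_j)$ and $\mathcal B(\partial_i)$ respectively gives
\[
\partial_j\omega_i=\partial_i\omega_j,\qquad D\omega_i=\partial_ib .
\]
Therefore the form
\[
\sum_i\omega_i\,\dd n_i+b\,\frac{\dd t}t-\dd\Big(\sum_in_il_i^0\Big)=p_0\frac{\dd t}t+\sum_ip_i\,\dd\lambda_i
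\]
is closed, and its coefficients lie in $K$.

Let $c$ be the coefficient of $t^0$ in $p_0$. Let $\Psi\in K$ be the solution of $\delta\Psi=p_0-c$ that has no $t^0$ term. Closedness gives $\delta(p_i-\partial\Psi/\partial\lambda_i)=\partial c/\partial\lambda_i$. The left side has no $t^0$ term, so both sides vanish. Hence $c\in\C$, and the form equals $\dd(\Psi+c\log t+\varphi(\la))$, where $\varphi$ is analytic on $U$ with algebraic gradient.

Split $\Psi=Q+\Psi_-$ into its parts with positive and negative exponents, and set
\[
\Phi=\sum_in_il_i^0+Q,\qquad h=t^ce^{\varphi}e^{\Psi_-}.
\]
Then $\partial_i(\Phi+\log h)=\omega_i$, which gives \eqref{eq:slow} and $(\sigma_i-1)(\Phi+\log h)=l_i$. Also $D(\Phi+\log h)=b$. So $(h,\Phi)$ is a formal solution of $(g_i,b)$.

\paragraph{Step 2. Logarithms of the shifts.}
Consider the system $(M_i/g_i,\,N-b)$, with operators $T_i=g_iS_i$ and $\mathcal D'=\mathcal D+b$. It is indecomposable, and $\det(M_i/g_i)=1$ and $\tr(N-b)=0$. For each $i$, the operator $T_i-1$ is small in a suitable basis. Hence
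\[
\nabla_i=\log T_i=-\sum_{k\ge1}(1-T_i)^k/k
\]
converges, and $T_i=\exp\nabla_i$. The operators $\nabla_1,\dots,\nabla_d,\mathcal D'$ commute.

Modulo terms of any prescribed norm, $T_i^k=\sum_m\binom km(T_i-1)^m$ is a polynomial in $k\in\mathbb N$, with linear coefficient $\nabla_i$. Comparing the linear coefficients in $T_i^k(fv)=\sigma_i^k(f)\,T_i^kv$ gives
\begin{equation}\label{eq:leibniz}
\nabla_i(fv)=\partial_i(f)\,v+f\,\nabla_iv .
\end{equation}
The same argument applies to $T_i^k(v_1\wedge\dots\wedge v_r)$. Since $T_i$ acts on $\bigwedge^rK^r=K$ as $\sigma_i$, it shows that the matrix of $\nabla_i$ has trace zero.

We have obtained a flat connection. In the coordinates $(t,\la)$ it is given by the commuting operators
\[
\Delta_0=\mathcal D'+\sum_i\delta(n_i)\nabla_i=\delta+B,\qquad\Delta_i=t^{\theta_i}\nabla_i=\frac\partial{\partial\lambda_i}+B_i,
\]
and $\tr B=0$. A subspace stable under these operators is stable under $\mathcal D'$ and the $T_i$. So $\Delta_0$ is pure, by Lemma~\ref{lem:split} and indecomposability.

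In any basis the trace of $B$ has the form $\delta f/f$, and hence norm at most $1$. A type $g\neq0$ would give a trace of norm $\|g\|>1$. So the type is $0$, and we may assume $\|B\|\le1$.

\paragraph{Step 3. Solving the connection.}
Let $C_0$ be the $t^0$ coefficient of $B$, and let $V_\mu\subset\F^r$ be its generalized eigenspaces. Choose real numbers $c(\mu)$ so that $\mu-c(\mu)$ depends only on $\mu$ modulo $\R$. Choose $p>\max|c(\mu)-c(\mu')|$.

The exponents of $t^{-1}$ in $B$ generate a monoid with finitely many elements in each bounded interval. The change of basis $1+t^{-\beta}X$ adds $(\operatorname{ad}C_0-\beta)X$ to the coefficient of $t^{-\beta}$ and keeps the earlier coefficients. After finitely many such changes, for $0<\beta\le p$, the coefficient of $t^{-\beta}$ maps each $V_\mu$ into $V_{\mu+\beta}$.

Now rescale $V_\mu$ by $t^{-c(\mu)}$. The new matrix is $B=C+(\text{small})$, where $C$ is block triangular over $\F$ with eigenvalues $\mu-c(\mu)$. Thus $\operatorname{ad}C-\beta$ is invertible for every real $\beta\ne0$. We can therefore solve
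\begin{equation}\label{eq:gauge}
\delta G+BG=GC,\qquad G=1+\sum_{\beta>0}G_\beta t^{-\beta},
\end{equation}
term by term. At first the entries of $G$ are only known to lie in the larger field $K_\F$.

In the basis $G$ we have $\Delta_0=\delta+C$, and commutation reads $\delta B_i+[C,B_i]=\partial C/\partial\lambda_i$. The invertibility above forces $B_i$ to be independent of $t$, so
\begin{equation}\label{eq:lax}
\partial C/\partial\lambda_i=[C,B_i].
\end{equation}
The traces of the powers of $C$ are therefore constant, and its eigenvalues are complex numbers. So each $\det(\operatorname{ad}C-\beta)$ with $\beta>0$ is a nonzero constant, and solving \eqref{eq:gauge} creates no new denominators. Hence $G\in\GL_r(K_R)$ for an admissible $R$.

Let $Z(\la)$ be an invertible analytic solution on $U$ of the flat system $\partial Z/\partial\lambda_i=-B_iZ$. By \eqref{eq:lax}, the matrix $L=Z^{-1}CZ$ is constant. So the columns of $Zt^{-L}$ are killed by $\Delta_0,\dots,\Delta_d$. They are then killed by $\mathcal D'$ and the $\nabla_i$, and fixed by the $T_i$. Here $T_i=\exp\nabla_i$ holds on $\mathcal N_U^r$, because both sides are $\sigma_i$-semilinear and agree on a basis.

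Let $G'\in\GL_r(K_R)$ be the product of all our changes of basis. Then $H=h\,G'Zt^{-L}$ and the scalar matrix $\Phi$ form a formal solution. The matrix $e^\varphi Z$ solves a flat system with algebraic coefficients. Hence all combinations of its entries with algebraic coefficients are D-finite. This proves Proposition~\ref{prop:formal}.\qed

\medskip
The next proposition is proved in Steps 4 and 5. We write $O(t^{-\infty})$ for a quantity that is $O(t^{-p})$ for every $p$, uniformly in $\la$.

\begin{proposition}\label{prop:analytic}
Let $(H,\Phi)$ be a formal solution on $U$ of the system of Lemma~\ref{lem:system}, and put $h_{jl}=\Re(\Phi_j-\Phi_l)$. Assume that
\begin{enumerate}
\item[(i)] the leading coefficient in $t$ of $\Pi(\bm\nu(\la,t))$ has no zero on $U$;
\item[(ii)] for some $t_0$, each $\partial_ih_{jl}$ has constant sign ($+$, $-$ or $0$) on $U\times[t_0,\infty)$.
\end{enumerate}
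Then $a$ has a sharp expansion on every box in the interior of $U$. Its exponential factors are among the $e^{\Phi_j}$, and its series are linear combinations of the entries of $\ell H$.
\end{proposition}

\paragraph{Step 4. From the lattice to a differential system.}
By Borel's lemma there is a smooth matrix function, defined for $\la$ near $U$ and large $t$, which has the asymptotic expansion $H$ together with all its derivatives. To build it, multiply the $k$-th term of $H$ by a cutoff vanishing for $t\le t_k$, with $t_k$ increasing fast enough. We call this function $H$ again. It is invertible for large $t$, and $H^{\pm1}$ are polynomially bounded.

For a lattice point $\n$, let $W_\n(t)$ be the value of $He^\Phi$ at the point $(\la,t)$ with $\bm\nu(\la,t)=\n$. By \eqref{eq:formal}, assumption (i) and Taylor's formula,
\begin{equation}\label{eq:approx}
W_{\n+\bm e_i}=\big(M_i(\n)+O(t^{-\infty})\big)W_\n,\qquad\frac{\dd}{\dd t}W_\n=O(t^{-\infty})\,W_\n .
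\end{equation}

Let $\Omega=U\times[t_0,\infty)$, with $t_0$ large. Call a matrix function $X$ on $\Omega$ \emph{negligible} if $e^\Phi Xe^{-\Phi}=O(t^{-\infty})$, and likewise for a matrix of $1$-forms. By \eqref{eq:slow}, $\Phi$ changes by $O(\log t)$ when $\bm\nu$ moves a bounded distance at fixed $t$. So $W_\n^{-1}O(t^{-\infty})W_{\n'}$ is negligible whenever $\n$ and $\n'$ are at bounded distance from $\bm\nu(\la,t)$.

Choose a smooth function $\chi$, compactly supported in $(-1,1)^d$, with $\sum_\n\chi(\bm x-\n)=1$. On $\Omega$ define
\begin{equation}\label{eq:u}
u(\la,t)=\sum_{\n\in\Z^d}\chi\big(\bm\nu(\la,t)-\n\big)\,W_\n(t)^{-1}Y(\n).
\end{equation}
When $\bm\nu(\la,t)=\n$ is a lattice point, we have $Y(\n)=He^\Phi u$.

Near a given point of $\Omega$, the sum involves only a lattice cube of bounded size. The compatibility of the $M_i$ provides an invertible matrix solution $\mathcal Y$ of the difference system on this cube, unique up to a constant right factor. Define $\mathcal U$ by \eqref{eq:u} with $\mathcal Y$ in place of $Y$, and fix $\n'$ in the cube. By \eqref{eq:approx},
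\[
W_\n^{-1}\mathcal Y(\n)=(1+\text{negligible})\,W_{\n'}^{-1}\mathcal Y(\n')
\]
throughout the cube. The forms $\dd[\chi(\bm\nu-\n)]$ are polynomially bounded and sum to zero. Using \eqref{eq:approx} again, we obtain
\[
\mathcal U=(1+\text{negligible})\,W_{\n'}^{-1}\mathcal Y(\n'),\qquad\dd\,\mathcal U=(\text{negligible})\,W_{\n'}^{-1}\mathcal Y(\n').
\]
So $\mathcal U$ is invertible, and $\omega=(\dd\,\mathcal U)\,\mathcal U^{-1}$ is negligible.

The form $\omega$ does not depend on $\mathcal Y$, so it is defined on all of $\Omega$, and $\dd u=\omega u$. The system $\dd v=\omega v$ has local fundamental matrices and $\Omega$ is simply connected. Its solutions on $\Omega$ therefore form a space of dimension $r$.

\paragraph{Step 5. Removing the negligible perturbation.}
We claim that $\dd X=\omega X$ has a matrix solution with $X-1$ negligible. We adapt Levinson's method \cite{Levi}, integrating each entry from its own base point. Put
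\[
\varepsilon(t)=\sup_{U\times[t,\infty)}\ \sum_{j,k}e^{h_{jk}}|\omega_{jk}|=O(t^{-\infty}).
\]
By (ii), there is a corner $\la^{jl}$ of $U$ such that $h_{jl}(\cdot,t)$ is nondecreasing along every segment ending at $\la^{jl}$. The function $\bar h_{jl}(t)=h_{jl}(\la^{jl},t)$ is a finite combination of terms $t^\alpha$ and $t^\alpha\log t$ with $\alpha>0$. For large $t_0$, it is therefore of one of two kinds on $[t_0,\infty)$. Either it is nondecreasing, or it is decreasing and $\bar h_{jl}(t)-\bar h_{jl}(t/2)\le-ct^\alpha$ for some $c,\alpha>0$. We also take $t_0$ so large that
\[
\operatorname{diam}(U)\,\varepsilon(t_0)+\int_{t_0}^\infty\varepsilon\le\frac12 .
\]

Fix $l$ and $t_1>t_0$. Let $x_{j}$ be the point $(\la^{jl},t_1)$ for the first kind and $(\la^{jl},t_0)$ for the second. Join any $x\in U\times[t_0,t_1]$ to $x_j$ by moving first to the corner and then along the $t$-axis. The function $h_{jl}$ is nondecreasing on this path. For a solution $v$, let $[v]$ be the maximum of $e^{h_{kl}}|v_k|$ over $k$ and over $U\times[t_0,t_1]$. Since $h_{jl}=h_{jk}+h_{kl}$, integration along the path gives
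\begin{equation}\label{eq:apriori}
e^{h_{jl}(x)}\,|v_j(x)-v_j(x_j)|\le[v]\int_{\text{path}}e^{h_{jl}(x)-h_{jl}}\,\varepsilon\le\tfrac12[v].
\end{equation}
It follows that the linear map $v\mapsto(v_j(x_j))_j$ is injective. By dimension it is bijective. Take $v$ with $v_l(x_l)=1$ and $v_j(x_j)=0$ for $j\ne l$. Since $h_{ll}=0$, \eqref{eq:apriori} gives $[v]\le2$.

For $x=(\la,t)$, the integral in \eqref{eq:apriori} is at most $\operatorname{diam}(U)\,\varepsilon(t)$ plus
\[
\int_t^\infty\varepsilon(s)\,\dd s\qquad\text{or}\qquad\int_{t_0}^te^{\bar h_{jl}(t)-\bar h_{jl}(s)}\varepsilon(s)\,\dd s,
\]
according to the kind. Both are $O(t^{-\infty})$; for the second, cut the integral at $t/2$. These bounds do not depend on $t_1$. As $t_1\to\infty$, the solutions $v$ stay in a bounded subset of a finite-dimensional space. We take a limit point as the $l$-th column of $X$. This proves the claim.

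The matrix $X$ is invertible, since $\det X\to1$. So $u=Xc$ for a constant vector $c$, and at lattice points
\[
Y(\n)=H\,\big(1+O(t^{-\infty})\big)\,e^\Phi c .
\]
Let $\mu=\max\{|e^{\Phi_j}|:c_j\ne0\}$. Multiplying by $\ell$ gives \eqref{eq:exp} with error $O(t^{-p}\mu)$. We also get $|Y(\n)|\ge t^{-C}\mu$. This gives \eqref{eq:low}, because $Y$ is a combination of finitely many shifts of $a$ with polynomially bounded coefficients.

Finally, we group the terms with equal exponential factors and discard those whose series is zero. Let $\mu'$ be the maximum modulus of the remaining factors. On a box in the interior of $U$, the two estimates just proved give
\[
t^{-C}\mu\le\max_{|\m|\le C}|a_{\n+\m}|\le t^{C'}\mu'+O(t^{-\infty})\mu .
\]
Hence $\mu'\le\mu\le t^{C''}\mu'$, and both estimates remain true with $\mu'$. This proves Proposition~\ref{prop:analytic}.\qed

\paragraph{Step 6. The exceptional set.}
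Apply Proposition~\ref{prop:formal} to the system of Lemma~\ref{lem:system}. For given $i,j,l$, consider the finite list of functions
\[
\kappa_{ji}-\kappa_{li},\qquad|\rho_{li}|^2-|\rho_{ji}|^2,\qquad\Re(w_{ji\beta}-w_{li\beta})\quad(\text{by increasing }\beta).
\]
By \eqref{eq:slow}, condition (ii) holds if each of them is either identically zero or nowhere zero on $U$.

These functions are polynomials in fixed elements of $R$ and their complex conjugates. For real $\la$, the conjugate of an algebraic function satisfies the conjugate equation. So all of them are roots $w$ of one nonzero polynomial in $\C[\la,w]$, which does not depend on the realization. Divide it by the largest possible power of $w$, and let $P_1(\la)\ne0$ be the constant term of the quotient. An analytic root that is not identically zero can vanish only where $P_1$ does.

Let $P_2$ be the leading coefficient of $\Pi(\bm\nu)$, and put $P=|P_RP_1P_2|^2\in\R[\la]$. A box on which $P$ has no zero lies in the interior of another such box, to which Proposition~\ref{prop:analytic} applies. We have $|J|\le r$, and $r$ depends only on $a$. This proves Theorem~\ref{thm:window}.\qed

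\section{The expansion along curves}\label{sec:curve}

To prove Theorem~\ref{thm:curve}, we show that a narrow enough window around $\ga$ has no exceptional set.

By Lemma~\ref{lem:closure}, the restriction of $a$ to $\n_0+\Lambda_\ga$ is holonomic. The coordinates on this coset extend to affine functions of $\n$ with integer coefficients, so the form of the expansion is preserved. We may therefore assume that $\Lambda_\ga=\Z^d$, that is,
\begin{equation}\label{eq:irr}
\m\cdot\ga\not\equiv0\qquad\text{for all }\m\in\Z^d\setminus\{0\}.
\end{equation}
Choose $\epsilon>0$ smaller than all exponents of $\ga$, and use the window $\n=\ga(t)+\la t^\epsilon$. Let $\Bbbk=K_\C$ and $\mathcal O=K_{\C[\la]}$. By \eqref{eq:irr}, every integer-linear polynomial has a nonzero constant as its leading coefficient, so it is a unit of $\mathcal O$. Thus the matrices of Lemma~\ref{lem:system} lie in $\GL_r(\mathcal O)$, and the closed subspace $\mathcal O^r\subset K^r$ is stable under the $S_i$.

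\paragraph{Step 1. The types are constant.}
Take an indecomposable summand of the system over $K$, with types \eqref{eq:type} and exponential factor $(\rh,\ka,Q)$. Compute $\partial_l\Phi$ directly and compare with \eqref{eq:slow}. This shows that all exponents of
\[
\sum_i\frac{n_i}{\rho_i}\frac{\partial\rho_i}{\partial\lambda_l}-\frac{\partial Q}{\partial\lambda_l}
\]
are smaller than $\epsilon$. For every exponent $\alpha$ of $\ga$, we deduce the identity in $\F$
\begin{equation}\label{eq:res}
\sum_i\frac{\gamma_{\alpha,i}}{\rho_i}\frac{\partial\rho_i}{\partial\lambda_l}=\frac{\partial q_\alpha}{\partial\lambda_l}.
\end{equation}
Suppose that some $\rho_i$ depends on $\lambda_l$. View all these functions as algebraic functions of $\lambda_l$, over the algebraic closure of the field generated by the other variables. Choose a place where this $\rho_i$ vanishes, and let $\m\in\Z^d\setminus\{0\}$ be the vector of orders of $\rho_1,\dots,\rho_d$ there. Taking residues in \eqref{eq:res} gives $\m\cdot\ga_\alpha=0$ for all $\alpha$, contrary to \eqref{eq:irr}. Hence all the types lie in $\Bbbk$.

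Group the summands with the same types. We get $K^r=\bigoplus_jV_j$, where $S_i$ is pure on $V_j$ of type $g_{ji}=\rho_{ji}t^{-\kappa_{ji}}\in\Bbbk$, and the tuples $(g_{ji})_i$ are distinct. Let $\pi_j$ be the projectors of this decomposition.

\paragraph{Step 2. The projectors have no poles.}
We show that $\pi_j$ preserves $\mathcal O^r$. It is a product of projectors onto pure components of the single operators $S_i$. So we fix $S=S_i$ and one of its types $g$. The operator $S$ is $\Bbbk$-linear. On its component of type $g'$ it satisfies $\|S-g'\|<\|g'\|$, for a suitable norm.

For $g'\ne g$, consider the operator $(S-g')/(g-g')$. It is a small perturbation of the identity on the component of type $g$, and it is small on that of type $g'$. It has norm at most $1$ on every component of type $g''$ with $\|g''\|\le\|g'\|$. Choose integers $k(g')\geq1$ successively, in order of increasing $\|g'\|$, each large enough. Then
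\[
X=\prod_{g'\ne g}\Big(\frac{S-g'}{g-g'}\Big)^{k(g')}
\]
is small on all components of type $g'\neq g$, while $X-1$ is small on the component of type $g$.

The iterates of $X$ under $x\mapsto3x^2-2x^3$ converge to the projector. They are polynomials in $S$ over $\Bbbk$, so they preserve $\mathcal O^r$. The same is therefore true of the limit.

\paragraph{Step 3. Trivialization in a narrower window.}
Define $\nabla_i=\sum_j\log(S_i/g_{ji})\,\pi_j$. These operators preserve $\mathcal O^r$ and commute with each other and with the $\pi_j$. They satisfy \eqref{eq:leibniz}, by the same proof. Since $\nabla_i$ is small for a suitable norm, there are $C$ and $\eta\in(0,\epsilon)$ with
\[
\|\nabla^{\bm k}\|\le Ce^{-2\eta|\bm k|}\qquad(\bm k\in\mathbb N^d,\ |\bm k|=k_1+\dots+k_d).
\]
Pass to the window $\bm s:=\n-\ga(t)=\la't^\eta$, with ring $\mathcal O'=K_{\C[\la']}$. The substitution $\la=\la't^{\eta-\epsilon}$ maps $\mathcal O$ into $\mathcal O'$. It does not increase norms, and it commutes with $\partial_i$, $\sigma_i$ and $D$. For $w\in\mathcal O^r$, the Taylor sum (compare \cite{Katz})
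\[
\hat w=\sum_{\bm k}\frac{(-\bm s)^{\bm k}}{\bm k!}\nabla^{\bm k}w
\]
converges in $\mathcal O'^r$. It is killed by every $\nabla_i$, and it agrees with $w$ at $\bm s=0$.

Take $w=\pi_jv$, where $v$ runs over a basis of the image of $\pi_j|_{\bm s=0}$ in $\Bbbk^r$, for each $j$. Let $G$ be the matrix with columns $\hat w$. Then $f=\det G$ is nonzero, and $\nabla_iG=0$ gives $\partial_if\in f\mathcal O'$. So all derivatives of $f$ lie in $f\mathcal O'$. The leading coefficient of $f$ is a nonzero polynomial, so one of these derivatives has a nonzero constant as its leading coefficient and is a unit. Hence $G\in\GL_r(\mathcal O')$.

On the image of $\pi_j$ we have $S_i=g_{ji}\exp\nabla_i$. So $S_i$ multiplies the corresponding columns of $G$ by $g_{ji}$. In the basis $G$, the matrix $M_i$ is thus block diagonal with scalar blocks $g_{ji}^{-1}$, and $N=-G^{-1}DG$. For $j\ne l$, \eqref{eq:compat} gives $g_{ji}^{-1}N_{jl}=g_{li}^{-1}\sigma_i(N_{jl})$. Comparing leading terms shows that $N_{jl}=0$. For $j=l$, it gives $(\sigma_i-1)N_{jj}=\kappa_{ji}$. So $N_j:=N_{jj}-\ka_j\cdot\n$ is killed by all $\sigma_i-1$, hence by all $\partial_i$, and its entries lie in $\Bbbk$.

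\paragraph{Step 4. Conclusion.}
Proposition~\ref{prop:formal} with $d=0$ gives a formal solution $H_j(t)e^{Q_j(t)}$ of $\delta y=N_jy$, with $Q_j$ diagonal. Then
\[
H=G\operatorname{diag}(H_j),\qquad\Phi=\operatorname{diag}\big(\ka_j\cdot\n\log t-\n\cdot\log\rh_j+Q_j(t)\big)
\]
is a formal solution of the original system on the box $\la'\in[-1,1]^d$.

Condition (i) of Proposition~\ref{prop:analytic} holds because $\Pi$ is a unit of $\mathcal O'$. Condition (ii) holds because $\partial_i\Phi$ does not depend on $\la'$. We obtain a sharp expansion on $[-\frac12,\frac12]^d$ whose coefficients are polynomials in $\la'$ and $\log t$. Substituting $\la'=\bm st^{-\eta}$ and reordering the terms gives Theorem~\ref{thm:curve}.\qed

\section{Discussions}\label{sec:disc}

\paragraph{Holonomic sequences.}
Let $\mathcal W$ be the algebra generated by $\C[\n]$ and the shifts $\tau_i^{\pm1}$ acting on sequences. Filter it by the spaces $\mathcal W_k$ suggested by \eqref{eq:hol}. If $a$ is holonomic, every element $u$ of a subquotient of $\mathcal M=\mathcal Wa$ satisfies $\dim\mathcal W_ku=O(k^d)$. The following facts are standard \cite{Zei,Tak}.

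\begin{lemma}\label{lem:closure}
The coefficients of a D-finite series form a holonomic sequence. The restriction of a holonomic sequence to a coset of a primitive sublattice is holonomic.
\end{lemma}

\begin{proof}
Choose a basis, containing $A$, of the span of the derivatives of $A$ over $\C(\z)$. Let $q$ be a common denominator of the matrices of the $z_i\,\partial/\partial z_i$. The generating series of the sequences \eqref{eq:hol} have coordinates of the form $(z_1\cdots z_d\,q)^{-k}$ times a polynomial of degree $O(k)$. This proves the first claim.

Holonomy is invariant under $\GL_d(\Z)$, so for the second claim it suffices to restrict to a hyperplane $n_d=c$. Let $v_k=\dim\mathcal W_ka$, and let $w_k$ be the analogous number for the restriction. The sequences in $\mathcal W_ka$ supported on the hyperplane form a space of dimension $O(k^{d-1})$, because $k$ translates of this space are independent in $\mathcal W_{2k}a$. This space is the kernel of multiplication by $n_d-c$. Restriction kills $(n_d-c)\mathcal W_{k-1}a$, so $w_k\le v_k-v_{k-1}+O(k^{d-1})$. Summing over the indices in $(k,2k]$, and using that $w_k$ is nondecreasing, gives $w_k=O(k^{d-1})$.
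\end{proof}

Lemma~\ref{lem:system} is a form of Sabbah's theorem on the poles of holonomic difference systems \cite{Sab}; see also \cite{LS}. We prove the precise version that we used.

\begin{proof}[Proof of Lemma~\ref{lem:system}]
Let $\mathcal S$ be the set of products of integer-linear polynomials, and let $\mathcal A=\mathcal S^{-1}\C[\n]$. Let $\mathfrak p\ne0$ be a prime of $\C[\n]$ disjoint from $\mathcal S$, whose variety has dimension $e$. Its stabilizer $\Gamma_{\mathfrak p}\subset\Z^d$ has rank at most $e-1$. Indeed, the variety is invariant under $\Gamma_{\mathfrak p}\otimes\C$. If the rank were $e$, the variety would be a translate of this rational subspace, and $\mathfrak p$ would meet $\mathcal S$.

\emph{Torsion.} We claim that $\mathcal S^{-1}\mathcal T=0$ for every $\C[\n]$-torsion subquotient $\mathcal T$ of $\mathcal M$. Otherwise some $u\in\mathcal T$ has as its annihilator a prime $\mathfrak p$ as above. For $\m$ in distinct cosets of $\Gamma_{\mathfrak p}$, the modules $\C[\n]\tau^\m u$ are quotients of $\C[\n]$ by distinct primes of the same dimension, so their sum is direct. At least $ck^{d-e+1}$ cosets meet the ball of radius $k$, and each contributes dimension at least $ck^e$ to $\mathcal W_{2k}u$. This contradicts the bound $O(k^d)$.

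So $\mathcal L=\mathcal S^{-1}\mathcal M$ embeds in $V=\C(\n)\otimes\mathcal M$. The bound on $\dim\mathcal W_ka$ also bounds the number of $\C[\n]$-independent elements of $\mathcal M$, so $V$ has finite dimension $r_0$.

\emph{Finite generation.} Let $L$ be the $\mathcal A$-span of a basis of $V$. The localizations $(\tau_iL)_q$ and $L_q$ agree for all $i$ and all prime elements $q$ of $\mathcal A$ outside a finite set $\mathcal E$. Fix any prime element $q$. Then $(\tau^{\m+\bm e_i}L)_q=(\tau^\m L)_q$ for $\m$ outside finitely many cosets of $\Gamma_q$.

The group $\Gamma_q$ has rank at most $d-2$. So any two lattice points far from $\Gamma_q\otimes\R$ are joined by a lattice path avoiding these cosets. Hence $(\tau^\m L)_q$ has one value $L'_q$ for all such points $\m$, and $\tau_iL'_q=L'_{\tau_iq}$.

We have $L'_q=L_q$ unless $q=\tau^{-\m}q_0$ with $q_0\in\mathcal E$ and $\m$ within a fixed distance of $\Gamma_{q_0}\otimes\R$. There are only finitely many such $q$. So $L'=\bigcap_qL'_q$ lies between $fL$ and $f^{-1}L$ for some polynomial $f\neq0$. It is thus finitely generated, and it is stable under the shifts. The image of $\mathcal M$ in $V/L'$ is torsion, so it vanishes by the claim. Therefore $\mathcal L\subset L'$ is finitely generated over $\mathcal A$.

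\emph{Freeness.} The Fitting ideal $\operatorname{Fitt}_{r_0-1}\mathcal L$ is zero, while $\operatorname{Fitt}_{r_0}\mathcal L$ is nonzero and stable under the shifts. Repeated differences of a nonzero polynomial in the latter give a nonzero constant, so it is the unit ideal. Hence $\mathcal L$ is projective. By Hilbert's syzygy theorem it has a finite free resolution. It follows that $\mathcal L\oplus\mathcal A^k$ is free for some $k\ge1$.

Let the shifts act on $\mathcal A^k$ coordinatewise, and let $y$ be a basis of $\mathcal L\oplus\mathcal A^k$, written as a column. Define $M_i\in\GL_r(\mathcal A)$ and $\ell$ by $\tau_iy=M_iy$ and $(a,0)=\ell y$. The $M_i$ are compatible because the shifts commute. Let $Y$ be the projection of $y$ to $\mathcal L$. The required identities hold in $\mathcal S^{-1}\mathcal M$, so they hold pointwise outside the zeros of some $\Pi\in\mathcal S$.
\end{proof}

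\paragraph{Growth rates and critical points.}
We now prove Corollary~\ref{cor:rate}. Apply Theorem~\ref{thm:window} to the window $\n=t\la$. Multiply $P$ by the nonzero forms $\ka_j\cdot\la$ from Proposition~\ref{prop:formal}. The shifts needed in \eqref{eq:low} are those of Lemma~\ref{lem:system}, so they do not depend on $U$.

In this window $D$ does not raise exponents. By \eqref{eq:formal}, $D\Phi_j$ therefore has no positive exponent. All its exponents are positive, so it is zero. Thus $\delta\Phi_j=\sum_in_i\partial_i\Phi_j$, and \eqref{eq:slow} gives $Q_j=-\ka_j\cdot\n+o(t)$. Since $|a_\n|\le e^{O(t)}$, the bound \eqref{eq:low} forces $\ka_j\cdot\la\le0$ for $j\in J$. The terms with $\ka_j\ne0$ thus decay faster than exponentially. The other terms give the formula for the limit, by \eqref{eq:exp} and \eqref{eq:low}.

Write an operator annihilating $A$ as $\sum_\m\z^\m p_\m(\z\,\partial/\partial\z)$, with $\m\in\Z^d$. Let $p_\m^{\rm top}$ be the homogeneous part of $p_\m$ whose degree is the order of the operator. Then $\sum_\m p_\m(\n-\m)\tau^{-\m}a=0$. By the proof of Lemma~\ref{lem:system}, this is an identity between $\ell$ and the $M_i$. So the same recurrence holds formally for $E_jf_j$. If $\ka_j=0$, the shift by $-\m$ multiplies $E_jf_j$ by $\rh_j^\m$ to leading order. Since $f_j\ne0$, we get
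\[
\sum_\m\rh_j(\la)^\m\,p_\m^{\rm top}(\la)=0.
\]
The left side is the principal symbol at $(\rh_j(\la),\la/\rh_j(\la))$.\qed

\paragraph{Scope of the results.}
The formal solution depends only on the recurrences. The particular sequence enters through the constant vector $c$ in Step~5 of Section~\ref{sec:window}. As with Theorem~A, the proof does not evaluate these constants or decide which of them vanish. Also, the estimates of Theorem~\ref{thm:window} are not claimed to be uniform as $\la$ approaches a zero of $P$. Such points are studied in narrower windows or by Theorem~\ref{thm:curve}.

\paragraph{Background and earlier work.}
Analytic combinatorics in several variables proceeds by deforming the Cauchy integral. For rational functions this theory is presented in \cite{PWM}, and its Morse-theoretic basis is established in \cite{BMP}. Algebraic singularities are treated, under hypotheses on the dominant points, in \cite{Gre,GMRW,BJP}. Chen's theorem \cite{Chen} treats $\Delta$-analytic functions, which need not be D-finite. It is the source of the stretched diagonal limits used here. When these methods apply, they also give the constants. They do not apply to divergent series or to general irregular singularities.

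On the side of difference equations, Aomoto \cite{Aom} studied solutions with prescribed asymptotics in a generic lattice direction, for systems arising from integrals of multivalued functions. Praagman \cite{Pra} gave a formal decomposition of commuting difference operators, which is the closest predecessor of Proposition~\ref{prop:formal}. Leinartas, Passare and Tsikh \cite{LPT} extended Poincar\'e's theorem on ratios of consecutive terms to several variables. For integrable differential systems, formal and asymptotic theories are developed in \cite{Ked,Maj}. To our knowledge, complete expansions of general holonomic sequences in several variables were previously available only along lines of rational direction, where Theorem~A applies to the restriction.

\end{document}
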